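# Complete Anderson localization on two-dimensional random Voronoi-Delaunay lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the tight-binding model on the planar random Voronoi-Delaunay lattice with uniformly distributed site potentials of width $W$. Numerical work has indicated that all its states are localized. We prove this for every $W>0$. Almost surely, the spectrum is the whole real line and is pure point, with exponentially decaying eigenfunctions. Exponential dynamical localization holds on every bounded energy interval. The proof exploits the random connectivity: rare cavities enclosed by a triangle turn bounded potentials into exact Cauchy potentials. Localization at $W=0$ is not established.

## 1 Introduction

Disorder can confine an electron to a finite region [1], and scaling theory predicts that arbitrarily weak potential disorder does so at all energies in two dimensions (2D) [2]. Proofs beyond one dimension were long restricted to strong disorder or spectral edges [3–5]. Such restrictions also appear in results for aperiodic point sets [6] and discrete disorder [7]. A recent preprint by OpenAI [8] obtains pure point spectrum on the square lattice for uniform potentials of any width. It asserts neither exponential decay of eigenfunctions nor dynamical localization.

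Less is known when the lattice itself is random. The coordination numbers of the Voronoi-Delaunay (VD) lattice are unbounded and strongly anticorrelated, and these correlations have been argued to modify phase transitions [9]. Grimm et al. [10] found level repulsion on a related tessellation. Puschmann, Cain, Schreiber and Vojta [11] performed a multifractal analysis of VD lattices. They concluded that all 2D states are localized for $W=0$, $2$ and $4$. Near the band center, however, their localization lengths exceeded the system size.

Here we prove complete localization on the 2D VD lattice for every $W>0$, including exponential decay and dynamical localization. We also show that the infinite lattice has no band edges, even at $W=0$.

Our method builds on Ref. [8]. From it we take the scattering energy of absorbing ports, its behavior under closing and thinning, and the ideas of using rare resonant cells and generic observation. The plan of Proposition 2 (adaptive data, a logarithmic profile and an analytic test function) is also taken from there. We give full proofs of what we use. The new ingredients are an exact substitution of Cauchy potentials, which replaces a hierarchy of approximate ones, a screening estimate on the random graph, and the passage to exponential and dynamical localization.

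Section 2 introduces the model, states the theorem and collects the scattering tools. Section 3 contains the proof, and Sec. 4 discusses its scope. Two geometric constructions are given in the Appendix.

## 2 Model and methods

### 2.1 Random Voronoi-Delaunay lattices

The sites form a Poisson process of unit density in $\mathbb R^2$. Two sites are joined by a bond if their Voronoi cells share an edge, or equivalently if they lie on the boundary of an empty disk [12]. Let $A$ be the adjacency matrix.

We use two elementary facts. First, in a region without empty disks of radius $\lambda$, bonds have length at most $2\lambda$ and are determined by nearby sites. Second, a site $x$ has a neighbor closer to any other given site $y$, namely the one whose Voronoi cell the segment $xy$ enters next.

Let $\Theta$ be the $3\times3$ matrix with zeros on the diagonal and ones elsewhere. The following lemma is proved in the Appendix.

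**Lemma 1.** *(a) For a dense set of real $E'$, there is a periodic point set with nondegenerate Delaunay triangulation that carries a real periodic solution of $A\psi=E'\psi$ without zeros.*

*(b) For each such set and each $R$, there is a finite configuration in a square, called a cavity, consisting of a core and three nested triangles $T_1,T_2,T_3$. Its graph is unaffected by small displacements and by sites outside the square, and has these properties:*

- *The core is a copy of part of the periodic set. Sites that were within distance $R$ of the origin keep their neighbors.*
- *Bonds between different members of the sequence core, $T_1$, $T_2$, $T_3$, exterior join consecutive members only.*
- *The adjacency matrix within each $T_j$, and between consecutive triangles, is $\Theta$.*

### 2.2 Anderson model

The Hamiltonian is
$$H=A+\sum_x v_x|x\rangle\langle x|,$$
with independent $v_x$ uniform on $[-W/2,W/2]$.

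It is almost surely essentially self-adjoint on finitely supported functions. Indeed, bond lengths and coordination numbers within distance $N$ of the origin are eventually bounded by a power of $\log N$. A smooth cutoff $\chi_N=\chi(\cdot/N)$ therefore satisfies $\|[H,\chi_N]\|_{\rm op}\to0$. If $\psi\in\ell^2$ solves $H\psi=\pm i\psi$, then $\|\chi_N\psi\|\le\|[H,\chi_N]\|_{\rm op}\|\psi\|$, so $\psi=0$.

**Theorem.** *Let $W>0$. Almost surely:*

1. *The spectrum of $H$ is $\mathbb R$. This also holds for $W=0$.*
2. *$H$ has an orthonormal basis of exponentially decaying eigenfunctions.*
3. *For every compact interval $J$ there is a nonrandom $m>0$ such that, for every site $x$ and some finite random $C_x$,*
$$\sup_{|f|\le1}\big|\langle x|f(H)\mathbf 1_J(H)|y\rangle\big|\le C_xe^{-m|x-y|}\quad\text{for all sites }y.$$

We will need the Wegner estimate [13]. For a finite set of sites $\Lambda$ chosen independently of the potentials,
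$$\mathbb P\big(\|(H_\Lambda-E)^{-1}\|_{\rm op}>t\big)\le C_W\,\mathbb E(\#\Lambda)/t.\tag{1}$$

### 2.3 Ports and scattering matrices

Fix a real energy $E$. A *system* is a finite set of sites $\Lambda$ with a subset $P$ of *ports*, at which the potential is replaced by $-i$. Let $G$ be its resolvent at $E$. A null vector would vanish on $P$, so $G$ exists whenever $H_\Lambda-E$ is invertible. This holds almost surely if the potentials have a joint density.

The Ward identity $\operatorname{Im}G=G^*\mathbf 1_PG$ shows that
$$S=1+2iG_{PP}$$
is unitary. It is also symmetric, and $\|G_{PP}\|_{\rm op}\le1$. Matrix norms without a subscript are Hilbert-Schmidt norms. For real functions $f,g$ on $P$, also viewed as diagonal matrices, put
$$Q_S(f,g)=\tfrac12\sum_{a,b}|S_{ab}|^2(f_a-f_b)(g_a-g_b)=\operatorname{tr}(fg-fSgS^*),$$
and $Q_S(f)=Q_S(f,f)$.

*Closing* a port $a$ means giving it a real potential $w_a$. If a set $M$ is closed and $R=P\setminus M$ remains, the resolvent identity gives
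$$S'=S_{RR}+S_{RM}Z(1-S_{MM}Z)^{-1}S_{MR},\qquad Z=\operatorname{diag}\frac{w_a+i}{w_a-i}.\tag{2}$$

Part (a) of the next lemma is from Ref. [8], part (b) is Lloyd's averaging [14], and part (c) is a form of the weak-$L^1$ bounds of Refs. [8,15].

**Lemma 2.** *Let the $w_a$, $a\in M$, be independent standard Cauchy variables.*

*(a) $\mathbb E\,Q_{S'}(f)\le Q_S(f)$ for every $f$ independent of them.*

*(b) $\mathbb E\,g(S')=g(S_{RR})$ for every polynomial $g$ in the matrix entries.*

*(c) For $x\in R$ and $O\subset R$, with an absolute constant $C$,*
$$\mathbb E\|S'_{Ox}\|^{1/2}\le\|S_{Ox}\|^{1/2}+C\|S_{OM}\|^{1/2}\|S_{Mx}\|^{1/2}.$$

*Proof.* The entries of $Z$ are independent and uniform on the unit circle. For (a) and (b), close one port $a$ at a time. Then $S'=S_{RR}+\gamma uu^\top$, with $u=S_{Ra}$ and $\gamma=z/(1-zS_{aa})$. Either $u=0$, or $\gamma$ is analytic on the closed disk and vanishes at $z=0$. The mean value property gives (b) and $\mathbb E\gamma=0$. After subtracting a constant so that $f_a=0$, the trace formula gives
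$$Q_{S'}(f)-Q_S(f)=-2\operatorname{Re}\big(\gamma\,u^\top fS_{RR}^*fu\big)-|\gamma|^2(u^*fu)^2.$$
This proves (a).

For (c), replace $Z$ by $\zeta Z$ with an independent uniform phase $\zeta$, and fix $Z$. The matrix $D(\zeta)=(1-\zeta S_{MM}Z)^{-1}$ has nonnegative real part in the disk, and $D(0)=1$. Kolmogorov's inequality yields $\mathbb E_\zeta|\langle u,Du\rangle|^{1/2}\le\sqrt2\,\|u\|$. By polarization and scaling,
$$\mathbb E_\zeta|\langle u,Du'\rangle|^{1/2}\le C\|u\|^{1/2}\|u'\|^{1/2}.$$
Take $u'=S_{Mx}$ and $u=(S_{OM}Z)^*\xi$, and average over a standard complex Gaussian vector $\xi$. ∎

## 3 Results

In Secs. 3.1–3.4 we fix $E\in\mathbb R$ and $W>0$, and constants may depend on both. The notation $O(r^{-\infty})$ means smaller than every inverse power of $r$.

### 3.1 Exact Cauchy potentials from cavities

The exterior sees a cavity only through the Schur complement of $H-E$ on $T_3$,
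$$\Sigma=\Theta+V_3-E-\Theta\,(\Theta+V_2-E-\Theta g\Theta)^{-1}\Theta .\tag{3}$$
Here $V_j$ is the diagonal matrix of potentials on $T_j$, and $g$ is the $T_1$ block of the resolvent of the core together with $T_1$. Let $\mu_0$ be the true law of the potentials in the cavity.

**Proposition 1.** *There are a cavity, a site $o$ in its core, and an absolutely continuous law $\mu_1$ of its potentials such that:*

- *under $\mu_1$, the potential $v_o$ is standard Cauchy and independent of the others, which lie in $[-W/2,W/2]$;*
- *the law of $\Sigma$ under $\mu_1$ has a bounded density with respect to its law under $\mu_0$.*

*Proof.* Put $\eta=W/6$.

*A narrow resonance.* Take $E'$ and $\psi$ from Lemma 1 with $|E-E'|<\eta/4$. The function $\varphi=\psi e^{-\epsilon|x|}$ solves the eigenvalue equation at $E$ with the potential
$$v=E-A\varphi/\varphi=E-E'+O(\epsilon).$$
Fix $\epsilon>0$ so that $|v|<\eta/2$. Put this potential on the core of the cavity of size $R$, and consider the system formed by the core and ports on $T_1$. Perturb the potential slightly, if necessary, so that $G$ exists.

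Cutting off $\varphi$ at radius $R/2$ produces a residual $\rho$ supported in the core, with $\|\rho\|_1\to0$ as $R\to\infty$. For a fixed site $x$ we have $\varphi(x)=\sum_yG_{xy}\rho(y)$. Hence $|G_{xy}|\to\infty$ for suitable core sites $y=y(R)$.

If $|G_{yy}|\ge|G_{xy}|$, take $o=y$. Otherwise choose $s\in[\eta/4,\eta/2]$ with $1+sG_{yy}\ne0$. Adding $s$ to $v_y$ changes $G_{xx}$ by $-sG_{xy}^2/(1+sG_{yy})$, whose modulus diverges. We then take $o=x$, with whichever of the two potentials gives the larger $|G_{xx}|$. In both cases all core potentials lie in $(-\eta,\eta)$, and $|G_{oo}|\to\infty$.

Now change $v_o$ from its present value $t_0$ to $t$. The $T_1$ block of the resolvent becomes
$$\hat G(t)=\hat G(t_0)-\frac{G_{T_1o}G_{oT_1}}{G_{oo}+(t-t_0)^{-1}}.$$
The Ward identity gives $\|G_{T_1o}\|^2\le|G_{oo}|$, so
$$\sup_{|t|\ge2\eta}\|\hat G(t)-\hat G(\infty)\|\le\frac1{\eta|G_{oo}|-1}\to0 .$$
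These blocks are contractions. Along a subsequence they therefore converge to one matrix $\hat G_*$, uniformly for $|t|\ge2\eta$.

The polynomial $\det(1+\hat G_*(V_1+i))$ equals one at $V_1=-i$. We can thus fix a real $V_1$, with entries in $(-\eta,\eta)$, at which it is nonzero. Closing $T_1$ with these values gives
$$g(t)=\big(1+\hat G(t)(V_1+i)\big)^{-1}\hat G(t)\to g_*\quad\text{uniformly for }2\eta\le|t|\le\infty,\tag{4}$$
with $g_*$ real symmetric.

*Compensation by the outer triangles.* Consider the map $(V_2,V_3)\mapsto\Sigma$ at $g=g_*$. It takes values in the six-dimensional space of real symmetric matrices. Its $V_3$ derivatives span the diagonal matrices. Its $V_2$ derivatives are $p_kp_k^\top$, where the $p_k$ are the columns of $\Theta(\Theta+V_2-E-\Theta g_*\Theta)^{-1}$.

If $V_2=s\mathbf 1$ and $s\to\infty$, the vectors $sp_k$ tend to $(0,1,1)$, $(1,0,1)$ and $(1,1,0)$. The off-diagonal parts of the $p_kp_k^\top$ are then independent. The Jacobian is therefore a nonzero rational function, and it is nonzero somewhere in $(-\eta,\eta)^6$.

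The inverse function theorem with the parameter $g$ now gives a neighborhood $\mathcal N$ of $g_*$ and nonempty open sets $\mathcal U'\subset\mathcal U\subset(-\eta,\eta)^6$ with the following properties. For $g\in\mathcal N$, the map $\Sigma(g,\cdot)$ is injective on $\mathcal U$, and its Jacobian is uniformly bounded above and away from zero. Moreover,
$$\Sigma(g,\mathcal U')\subset\Sigma(g',\mathcal U)\qquad(g,g'\in\mathcal N).\tag{5}$$

*Comparison of laws.* By (4), we can fix $R$ so that $g(t)\in\mathcal N$ for $2\eta\le|t|\le\infty$. By compactness, this persists when the other potentials of the core and of $T_1$ vary in a small open set $\mathcal V$. Let $\mu_1$ be the product of the uniform laws on $\mathcal V$ and $\mathcal U'$ with the Cauchy law for $t$.

On $\{|t|<2\eta\}$, we have $\mu_1\le C\mu_0$ directly. On $\{|t|\ge2\eta\}$, we compare with the part of $\mu_0$ carried by $\mathcal V\times\mathcal U\times\{2\eta<t<3\eta\}$. Both have $g\in\mathcal N$. By (5) and the Jacobian bounds, the first image measure of $\Sigma$ is at most a constant times the second. ∎

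Divide the plane into square *tiles* large enough for this cavity, and take their side as the unit of length. With positive probability, the sites of a tile are exactly a small displacement of the cavity configuration. Let $h$ be the density in Proposition 1, and put $q=1/(2\|h\|_\infty)$. In each such tile, independently, do the following:

- with probability $q$, draw the potentials from $\mu_1$ and *mark* the site $o$;
- otherwise, draw them from $(1-qh(\Sigma))\mu_0/(1-q)$.

This defines the *marked model*. Its tiles are independent and identically distributed. Given the sites and marks, its potentials have a joint density, and the marked potentials are independent standard Cauchy variables.

The law of every $\Sigma$ is unchanged. Consequently, in any finite union of tiles, the resolvent entries between sites not strictly inside a modified $T_3$ have the same joint law as in the true model. This remains true if one tile is left unmodified.

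### 3.2 Screening by sparse ports

A *box* is a square union of tiles, and $B_N=[-N,N]^2$. Distances to boxes are measured in the maximum norm, and $|X|$ denotes area. From now on, a system consists of the sites in a box. All its *boundary sites*, those with a neighbor outside the box, are ports. Marked sites are never boundary sites.

Give the tiles independent uniform labels in $[0,1]$, and let $P_p$ be the set of marked sites with label at most $p$. Write $\omega_p$ for all random data except the Cauchy values on $P_p$. A system is *at level $p$* in a region if its potentials there are those of the marked model and its non-boundary ports there are exactly its sites in $P_p$.

**Lemma 3.** *Fix $0<p\le1$. For every box $X$ and every $n\ge1$ there is an event $\mathcal G(X,n)$, determined by $\omega_p$ within distance $4n$ of $X$, of probability at least $1-C|X|e^{-cn}$. On this event, the following hold for every system at level $p$ in the collar $0<\operatorname{dist}(\cdot,X)\le n$ and every port $a\in X$.*

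*(a) $\sum_{b:\operatorname{dist}(b,X)>n}|S_{ab}|^2\le Ce^{-cn}$.*

*(b) If a second system has the same sites, ports and potentials within distance $n$ of $X$, then $|S_{ab}-S'_{ab}|\le Ce^{-cn}$ for all ports $b$ within that distance.*

*The constants depend on $p$.*

*Proof. Counting zeros.* Let $H^p$ be the marked Hamiltonian with potential zero on $P_p$. Suppose that a real $\psi$ vanishes on $P_p$ and solves $H^p\psi=E\psi$ on a finite set $D$. Let $U$ be its support within $D$ and the neighbors of $D$. Let $Z$ be the set of its zeros in $D$ adjacent to $U$. We claim that almost surely, for all such $D$ and $\psi$,
$$\#Z\le\Delta^2\,\#(U\setminus D),\tag{6}$$
where $\Delta$ bounds the coordination numbers of $D$ and its neighbors.

At least $\#Z/\Delta^2$ sites of $Z$ have disjoint neighborhoods. The equations on $Z$ therefore confine $\psi|_U$ to a linear space of dimension at most $\#U-\#Z/\Delta^2$, which does not depend on the potentials. On $U\cap D$, the potential $v=E-A\psi/\psi$ is a smooth function of $\psi|_U$. If (6) fails, that dimension is less than $\#(U\cap D)$, and $v|_{U\cap D}$ lies in a Lebesgue null set. There are countably many triples $(D,U,Z)$, so the claim follows.

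*Observation.* Divide the plane into blocks of large even side $\ell$. For a block $\beta$, let $\beta^j$ be the concentric square of side $(2j+1)\ell$. Put $\lambda=\lceil\ell^{1/10}\rceil$. With probability tending to one as $\ell\to\infty$, every box of side $\lambda$ in $\beta^4$ contains a site of $P_p$ and at most $C\lambda^2$ sites. Bonds meeting $\beta^3$ then have length $O(\lambda)$, and $\Delta=O(\lambda^2)$.

Suppose that $\psi$ solves the equation in $\beta^2$ and vanishes on $P_p\cap\beta^2$. Let $u(s)$ count its nonzero sites in the concentric square of half-side $s$. By the second fact in Sec. 2.1, each nonzero site is joined to $P_p$ by a path of diameter $O(\lambda)$. The first zero on this path is adjacent to the support. Thus (6) gives, for integer $s\le2\ell$,
$$u(s-C\lambda)\le C'\lambda^6\big[u(s+C\lambda)-u(s-C\lambda)\big].$$
If $u(3\ell/2)\ge1$, iteration yields $u(5\ell/2)\ge\exp(c\ell/\lambda^7)$, which exceeds the number of sites. Hence $\psi=0$ in $\beta^1$.

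By finite-dimensional linear algebra, all complex functions $\psi$ then satisfy
$$\sum_{\beta^1}|\psi|^2\le C_\ell\sum_{\beta^2}\Big(|(H^p-E)\psi|^2+\mathbf 1_{P_p}|\psi|^2\Big)\tag{7}$$
with some finite constant. Call $\beta$ *good* if the conditions on the small boxes hold and (7) holds with a prescribed deterministic $C_\ell$. Choosing first $\ell$ and then $C_\ell$ large makes this as likely as we wish. Goodness depends only on $\omega_p$ in $\beta^4$.

*Decay of the current.* The *depth* of a block is the least number of good blocks in a chain of touching blocks that joins it to $X$. There are at most $8^k$ chains of length $k$ from a given block, and goodness has finite range of dependence. A Peierls estimate therefore shows that all blocks reaching beyond distance $n$ from $X$ have depth at least $c_0n$, except with probability $C|X|e^{-cn}$. Let $\mathcal G(X,n)$ be this event, with the added requirement that no empty disk of radius $n/20$ is centered within distance $3n$ of $X$. For bounded $n$, take the event to be empty.

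Let $\psi=G_{\cdot a}$, extended by zero, and let $D_k$ be the set of sites of depth at most $k$. Put
$$\alpha_k=\sum_{b\in P\setminus D_k}|\psi(b)|^2\le1,\qquad \Phi_k=\sum_{x\in D_k,\ y\notin D_k,\ x\sim y}\big(|\psi(x)|^2+|\psi(y)|^2\big).$$
Multiply the equation for $\psi$ by $\bar\psi$, sum outside $D_k$, and take the imaginary part. This gives $\alpha_k\le\Phi_k$.

Let $6\le k\le c_0n-5$. Every bond in $\Phi_k$ meets a good block $\beta$ of depth $k+1$, so both its ends lie in $\beta^1$. The square $\beta^3$ lies in the collar, at depths between $k-2$ and $k+4$. In $\beta^2$, the residual $(H^p-E)\psi$ is supported on ports and on exterior neighbors of boundary sites. It is bounded by the values of $\psi$ on the ports in $\beta^3$. Therefore (7) gives
$$\alpha_{k+4}\le\alpha_k\le\Phi_k\le C(\alpha_{k-3}-\alpha_{k+4}).$$
Hence $\alpha_k$ and $\Phi_k$ decay exponentially in $k$. Since $|S_{ab}|=2|\psi(b)|$ for $b\ne a$, this proves (a).

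For (b), take the largest allowed $k$. If $b\notin D_k$, both entries are exponentially small. If $b\in D_k$, put $\psi'=G'_{\cdot b}$. Green's identity gives
$$G'_{ab}-G_{ba}=\sum_{x\in D_k,\ y\notin D_k,\ x\sim y}\big(\psi'(x)\psi(y)-\psi(x)\psi'(y)\big).$$
The sum $\Phi_k$ formed with $\psi'$ is bounded by (7), because its source contributes only a constant. The Cauchy-Schwarz inequality proves (b). ∎

### 3.3 Vanishing of the conductivity

For a tile $z$ and a coordinate index $\nu\in\{1,2\}$, put
$$e^\nu_{z,n}=\tfrac12\sum_{a\in z}\ \sum_{b:\operatorname{dist}(b,z)\le n}|S_{ab}|^2(a_\nu-b_\nu)^2 .$$

**Lemma 4.** *(a) For the level-$p$ system on $B_N$, the conductivity*
$$\sigma_\nu(p)=\lim_{N\to\infty}\mathbb E\,Q(x_\nu)/|B_N|$$
*exists, is finite, and is nondecreasing in $p$.*

*(b) Fix $\delta>0$, put $n=\lfloor r^{1/10}\rfloor$, and let $Z\subset B_{8r}$ be a union of tiles. Outside an $\omega_p$-event of probability $O(r^{-\infty})$,*
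$$\Big|\sum_{z\subset Z}e^\nu_{z,n}-\sigma_\nu(p)|Z|\Big|\le\delta r^2$$
*for every system that is at level $p$ within distance $n$ of $Z$ and whose box contains the $2n$-neighborhood of $Z$.*

*(c) There is $C_0=C_0(E,W)$ such that, for each $h\in C^1_c(\mathbb R^2)$ and all sufficiently large $r$,*
$$\mathbb E\,Q\big(h((\cdot-y)/r)\big)\le C_0\int|\nabla h|^2.$$
*This holds uniformly in $y$ and over systems of the marked model whose non-boundary ports are marked sites chosen independently of the Cauchy values.*

*Proof.* The number of ports in a tile has uniformly bounded moments. At level $p$, Lemma 3(a) therefore gives
$$\mathbb E\sum_{a\in z}\ \sum_{\operatorname{dist}(b,z)>n}|S_{ab}|^2\le Ce^{-cn}.\tag{8}$$

On $\mathcal G(z,n)$, let $\xi_{z,n}$ be the value of $e^\nu_{z,n}$ for the level-$p$ system on the $2n$-neighborhood of $z$. Set it to zero otherwise. It is $O(n^2)$ and depends only on $\omega_p$ within distance $4n$ of $z$. By (8) and Lemma 3(b),
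$$|\mathbb Ee^\nu_{z,\infty}-\mathbb E\xi_{z,n}|\le Ce^{-cn}$$
in every box containing that neighborhood. Hence $\mathbb E\xi_{z,n}$ converges. Tiles near the boundary contribute a bounded amount each, so its limit is $\sigma_\nu(p)$. Monotonicity follows from Lemma 2(a).

For (b), Lemma 3(b) lets us replace each $e^\nu_{z,n}$ by $\xi_{z,n}$. These variables split into $O(n^2)$ families of independent variables. Hoeffding's inequality bounds the probability of the stated deviation by $Cn^2\exp(-cr^2/n^6)$.

For (c), Lemma 2(a) reduces the claim to $p=1$. Bound each difference of the profile by the distance times the supremum of the gradient along the segment, and use (8). The resulting sums over tiles are Riemann sums for $\int|\nabla h|^2$, with summable weights $Cn^2e^{-cn}$. ∎

**Proposition 2.** *$\sigma_\nu(p)\to0$ as $p\to0$.*

*Proof.* Suppose that the limit $\sigma$ is positive. Put $F=x_\nu$ and $\epsilon=\min(1,\sigma)/100$.

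In 2D, a logarithmic profile can change from zero to one with arbitrarily small Dirichlet integral. We can thus fix integers $K,K'$ and a function $h\in C^1_c$, supported in $B_K\setminus B_2$ and equal to one on $B_{K'+1}\setminus B_{K'}$, such that
$$C_0\int|\nabla h|^2\le\epsilon/10.$$
Also fix $h_1\in C^1_c$ supported in $B_2$ and equal to $x_\nu$ on $B_1$. Put $C_1=C_0\int|\nabla h_1|^2$. None of these choices depends on $p$. We now fix $p$, then take $r$ large and even, then $p'<p$ small, and finally let $N\to\infty$.

Divide $B_N$ into squares of side $2Kr$, and discard those touching its boundary. Let $c_j$ be the centers of the others. Consider the system $S$ whose marked ports are $P_{p'}$ together with the sites of $P_p$ in the *islands* $c_j+B_r$. Put
$$\varphi_j=r\,h_1((\cdot-c_j)/r),\qquad Y_j=\sum_{a\in c_j+B_r}\sum_b|S_{ab}|^2(F_a-F_b)^2 .$$
Lemmas 2(a) and 4 give
$$\mathbb EQ(F)\le(\sigma_\nu(p)+o(1))|B_N|,\qquad \mathbb EQ(\varphi_j)\le C_1r^2.\tag{9}$$
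We claim that
$$\mathbb E|Q(F,\varphi_j)|\ge\sigma r^2/10-Cr^{-5}\,\mathbb EY_j.\tag{10}$$

*Proof of (10).* Move the origin to $c_j$. Let $I$ be the ports in this island, let $O$ be all other ports, and put $R=I\cup O$. Open as additional ports the set $M$ of sites of $P_p\setminus P_{p'}$ in the ring $B_{(K'+1)r}\setminus B_{K'r}$. Call the resulting matrix $S^\circ$, and put $\hat S=S^\circ_{RR}$. Consider four conditions:

1. $B_{Kr}$ contains no boundary site and no site of $P_{p'}$.
2. $\|S^\circ_{MR}\|^2\le\epsilon$.
3. $\|\hat S_{OI}\|\le r^{-10}$.
4. $\frac12\sum_{a,b\in I}|\hat S_{ab}|^2(F_a-F_b)^2\ge\sigma r^2/2$.

The first has probability close to one. When it holds, $\|S^\circ_{MR}\|^2=Q_{S^\circ}(h(\cdot/r))$, so the second costs probability at most $1/10$. The third follows with high probability from Lemma 3(a), with $X=B_{K'r}$ and $n=r$. The fourth follows from Lemma 4(b), with $Z=B_{r/2}$. All four thus hold with probability at least $1/2$. They do not involve the Cauchy values on $M$, and we assume them from now on.

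On $R$ we have $\varphi_j=\varphi:=F\mathbf 1_I$. Define the polynomial
$$g(T)=\det T\,\operatorname{tr}(F\varphi)-\operatorname{tr}(FT\varphi\operatorname{adj}T),$$
where $\operatorname{adj}$ is the adjugate. Since $S$ is unitary, $|g(S)|=|Q(F,\varphi)|$. Averaging over the values on $M$, Lemma 2(b) gives
$$\mathbb E_M|Q(F,\varphi)|\ge|g(\hat S)|.$$

We have $\hat S^*\hat S=1-(S^\circ_{MR})^*S^\circ_{MR}$. By condition 2, $|\det\hat S|\ge1/2$ and $\|\hat S^{-1}\|_{\rm op}\le2$, and $\hat S^{-1}-\hat S^*$ has trace norm at most $2\epsilon$. Now
$$\frac{g(\hat S)}{\det\hat S}=\operatorname{tr}F_I^2-\operatorname{tr}\big(F_I\hat S_{II}F_I(\hat S^{-1})_{II}\big)-\operatorname{tr}\big(F_O\hat S_{OI}F_I(\hat S^{-1})_{IO}\big).$$
Replacing $\hat S^{-1}$ by $\hat S^*$ in the second term costs at most $2\epsilon r^2$. The first two terms are then together at least $\sigma r^2/2$, by condition 4 and because the row sums of $|\hat S_{ab}|^2$ are at most one.

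For the last term, the identity $[\mathbf 1_I,\hat S^{-1}]=-\hat S^{-1}[\mathbf 1_I,\hat S]\hat S^{-1}$ and condition 3 give $\|(\hat S^{-1})_{IO}\|\le Cr^{-10}$. Also $\hat S=\mathbb E_MS$, so Jensen's inequality gives
$$\|F_O\hat S_{OI}\|^2\le2\,\mathbb E_MY_j+8r^4.$$
The last term is therefore at most $Cr^{-5}(1+\mathbb E_MY_j)$ in modulus. Taking expectations proves (10).

*Lowering the energy.* Since $\sum_jY_j\le2Q(F)$, the average of $\mathbb EY_j$ over $j$ is $O(r^2)$. By (10), the average of $\mathbb E|Q(F,\varphi_j)|$ is at least $\sigma r^2/20$ for large $r$. Set
$$f=F-\kappa\sum_j\operatorname{sgn}Q(F,\varphi_j)\,\varphi_j,\qquad\kappa=\frac{\sigma}{40C_1}.$$
The $\varphi_j$ have disjoint supports, so $Q(\sum_j\pm\varphi_j)\le2\sum_jQ(\varphi_j)$. Together with (9), this yields
$$\mathbb EQ(f)\le\big(\sigma_\nu(p)-\gamma+o(1)\big)|B_N|,\qquad\gamma=\frac{\sigma^2}{3200\,C_1K^2}.$$

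The function $f$ does not depend on the Cauchy values of the open ports. By Lemma 2(a), the same bound holds after closing all marked ports outside $P_{p'}$. In that level-$p'$ system, $\sqrt Q$ is a seminorm and
$$Q(f-F)\le2\sum_{a\in P}(f_a-F_a)^2\le Cr^2\,\#P.$$
The expected number of ports is at most $p'|B_N|+O(N)$. Letting $N\to\infty$ gives
$$\sqrt{\sigma_\nu(p')}\le\sqrt{\sigma_\nu(p)-\gamma}+Cr\sqrt{p'}.$$
Let $p'\to0$ at fixed $r$ and $p$. We obtain $\sigma\le\sigma_\nu(p)-\gamma$ for every $p$, with $\gamma>0$ independent of $p$. This is impossible as $p\to0$. ∎

### 3.4 Decay of the Green function

Let $z_0=[0,1]^2$, and let $\partial B_L$ denote the boundary sites of $B_L$. For the true model, define
$$\Gamma_L(E)=\sum_{x\in z_0}\sum_{u\in\partial B_L}\big|(H_{B_L}-E)^{-1}_{xu}\big|^2,$$
with the value $\infty$ if $E$ is an eigenvalue of $H_{B_L}$.

**Proposition 3.** *For every $\alpha>0$, $\ \mathbb P(\Gamma_L(E)>L^{-\alpha})=O(L^{-\infty})$.*

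*Proof.* Use the marked model with $z_0$ left unmodified. Given $\delta>0$, choose $p$ with $\sigma_1(p),\sigma_2(p)\le\delta$.

For $x\in z_0$, let $S^{(r)}$ be the system on $B_L$ with ports at $x$, on the boundary, and on $P_p\setminus B_r$. Put
$$t_x(r)=\big(1-|S^{(r)}_{xx}|^2\big)^{1/2}.$$
Let $\sqrt L\le r\le L/16$. Closing the marked ports in $B_{8r}\setminus B_{2r}$ gives a system $S^\circ$. Its ports are $x$, the wall $M=P_p\cap(B_{2r}\setminus B_r)$, and a remaining set $O$. Closing $M$ as well gives $S^{(8r)}$.

The following estimates hold outside an $\omega_p$-event of probability $O(L^{-\infty})$. The set $O$ lies outside $B_{8r}$, and Lemma 3 with $X=B_r$ gives
$$\|S^\circ_{Ox}\|=O(L^{-\infty}),\qquad\|S^\circ_{Mx}\|^2\le1-|S^\circ_{xx}|^2\le t_x(r)^2+O(L^{-\infty}).$$

Let $f$ equal one on $B_{3r}$, vanish outside $B_{7r}$, and have Lipschitz constant at most $1/r$. In $Q_{S^{(r)}}(f)$, pairs with a port in $B_{2r}$ are negligible by Lemma 3(a). So are pairs at distance greater than $r^{1/10}$. Lemma 4(b), with $Z=B_{7r}\setminus B_{2r}$, bounds the rest. Hence $Q_{S^{(r)}}(f)\le C\delta$ for large $L$, with an absolute constant $C$.

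Since $\|S^\circ_{OM}\|^2\le Q_{S^\circ}(f)$, Lemma 2(a) bounds its average over the newly closed values by $C\delta$. These values do not enter $t_x(r)$. Lemma 2(c) now shows that $\tau(r)=\mathbb E\sum_{x\in z_0}t_x(r)^{1/2}$ obeys
$$\tau(8r)\le C_2\,\delta^{1/4}\tau(r)+O(L^{-\infty}),$$
with $C_2$ absolute.

We can iterate this $\frac12\log_8L-O(1)$ times. We then close all remaining marked ports. This does not increase the mean of $1-|S_{xx}|^2=Q(\mathbf 1_x)$. Because $\delta$ is arbitrary, the systems with ports $P=\{x\}\cup\partial B_L$ satisfy
$$\mathbb E\sum_{x\in z_0}\epsilon_x^2=O(L^{-\infty}),\qquad\epsilon_x=\|G_{x,\partial B_L}\|.\tag{11}$$

It remains to remove these ports. Let $G^0$ be the $P$ block of $(H_{B_L}-E)^{-1}$, and put $Y=1+\|G^0\|_{\rm op}$. With $D=\operatorname{diag}(v_a+i)$ on $P$, the resolvent identity reads
$$(1+G_{PP}D)(1-G^0D)=1.$$
Both $D$ and $D^{-1}$ are bounded. Row $x$ of this identity is
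$$(1+G_{xx}D_x)\,(1-G^0D)_{x\cdot}=\mathbf 1_x+O(\epsilon_xY).$$
If $\epsilon_xY$ is small, its diagonal entry gives $|1+G_{xx}D_x|\ge c/Y$. The other entries then give
$$\|G^0_{x,\partial B_L}\|\le C\epsilon_xY^2.$$
If $\epsilon_xY$ is not small, this bound is trivial. By Sec. 3.1, the resolvent block on $z_0\cup\partial B_L$ has the same law as in the true model. The proposition follows from (1), (11) and Markov's inequality. ∎

### 3.5 Exponential and dynamical localization

We return to the true model. Fix an energy $E_0$ and keep the tiles belonging to it. We adapt the multiscale analysis of Refs. [3,4] to the random graph.

Let $B_L(z)$ be the translate of $B_L$ that takes $z_0$ to the tile $z$. Call it *tame* if $B_{2L}(z)$ contains at most $L^3$ sites and no empty disk of radius $\sqrt L$. This fails with probability $O(L^{-\infty})$.

Given a number $\theta_L$, call the box *$E$-regular* if it is tame and the translate of $\Gamma_L$ satisfies $L^5\Gamma_L(E)^{1/2}<\theta_L$. This depends only on the data in $B_{2L}(z)$. Every solution of $H\psi=E\psi$ in an $E$-regular box obeys
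$$|\psi(x)|\le\theta_L\max_{|y-x|_\infty\le\bar L}|\psi(y)|\quad(x\in z),\qquad\bar L=L+3\sqrt L.\tag{12}$$

**Lemma 5.** *There are a compact interval $J$ with $E_0$ in its interior, constants $m>0$ and $L_0$, and numbers $\theta_L\le e^{-mL}$ such that*
$$\mathbb P(B_L\text{ is not }E\text{-regular})\le L^{-20}\qquad(E\in J,\ L\ge L_0).$$

*Proof.* For $L_0\le L\le L_0^2$, put $\theta_L=L^{-200}$. If $L_0$ is large, Proposition 3 gives the bound at $E_0$ with an extra factor $1/2$. Regularity is an open condition in $E$. By Fatou's lemma, the bound extends to an interval $J$ for these finitely many scales.

For $L'>L_0^2$, put $L=\lceil L'^{2/3}\rceil$. Assume the bound at scale $L$ with $\theta_L=e^{-m_LL}\le L^{-200}$, and define
$$m_{L'}=m_L(1-40L^{-1/2}).$$
This keeps $\inf m_L$ positive and gives $\theta_{L'}\le L'^{-200}$.

By independence and (1), the following hold except with probability $CL^{-34}\le L'^{-20}$:

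- All tiles $z\subset B_{L'}$ with irregular $B_L(z)$ lie within distance $4L$ of one tile $y\subset B_{L'}$.
- The boxes $B_{L'}$ and $B_{10L}(y)$ are tame, and their resolvents have norm at most $L^{40}$.

Let $\psi$ be the resolvent column of $B_{L'}$ at a boundary site. It is bounded by $L^{40}$ and solves the eigenvalue equation in $B_{L'-L}$. Let $x$ lie in an irregular tile. If $B_{13L}(y)\subset B_{L'-L}$, expanding first in $B_{10L}(y)$ and then using (12) gives
$$|\psi(x)|\le CL^{46}\theta_L\max_{B_{13L}(y)}|\psi|\le\tfrac12\max_{B_{13L}(y)}|\psi|.$$

Put $u(s)=\max_{B_s}|\psi|$. If $s\le L'-3L$ and $|s-|y|_\infty|>13L$, a nonzero maximum is thus attained in a regular tile. Hence $u(s)\le\theta_Lu(s+\bar L)$ for these $s$, and
$$u(1)\le L^{40}\theta_L^{L'/\bar L-31}.$$
It follows that
$$L'^5\,\Gamma_{L'}^{1/2}\le L^{52}\theta_L^{L'/\bar L-31}<\theta_L^{L'/\bar L-32}\le\theta_{L'}.\qquad∎$$

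*Proof of the Theorem.* In a tame box, $\Gamma_L$ is a rational function of $E$ of degree at most $2L^3$, apart from its values at the eigenvalues. The irregular energies in $J$ thus form at most $CL^3$ closed intervals, possibly points. For a box that is not tame, they form the single interval $J$.

Two such sets intersect only if a left endpoint of one belongs to the other. For tiles $z,z'$ at a large distance $d$, take $L=\lfloor d/5\rfloor$. The two sets are then independent. Conditioning on either box and applying Lemma 5 at its endpoints gives
$$\mathbb P\big(B_L(z)\text{ and }B_L(z')\text{ are both irregular at some }E\in J\big)\le CL^{-17}.$$
By the Borel-Cantelli lemma, for each $z$ this happens for only finitely many $z'$.

We pass to spectral measures as in Ref. [16]. Let $\mu_{xy}(\cdot)=\langle x|\mathbf 1_{(\cdot)}(H)|y\rangle$, and let $\rho_E(x,y)$ be their densities with respect to a common dominating measure. For almost every $E$, these densities solve the eigenvalue equation in each variable. For $x\in z$ and $y\in z'$, apply (12) in whichever box is $E$-regular, and integrate over $J$. Each $\mu_{xy}$ has total variation at most one, so
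$$|\mu_{xy}|(J)\le\theta_L\Big(\sum_{u\in B_{2L}(z)}|\mu_{uy}|(J)+\sum_{u\in B_{2L}(z')}|\mu_{xu}|(J)\Big)\le2L^3e^{-mL}.$$
This is statement 3 on $J$, with a smaller $m$. Since $E_0$ was arbitrary, compactness extends it to every compact interval.

Taking $f(E)=e^{-itE}$, the RAGE theorem excludes continuous spectrum. Taking $f=\mathbf 1_{\{E\}}$ shows that the vectors $\mathbf 1_{\{E\}}(H)|x\rangle$ decay exponentially. They span a dense subspace of the eigenspace, and Gram-Schmidt orthogonalization gives statement 2.

Finally, cutoffs of the periodic solutions in Lemma 1 are approximate eigenfunctions of $A$ at $E'$, with relative error tending to zero. Every cavity occurs infinitely often almost surely, and does so with all its potentials arbitrarily close to zero. Weyl's criterion puts a countable dense set of these $E'$ in the spectrum, for any $W\ge0$. This proves statement 1. ∎

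## 4 Conclusion

On the planar random VD lattice, arbitrarily weak uniform potentials localize all states exponentially and dynamically. This proves the numerical finding of Ref. [11] for $W=2$ and $W=4$, extends it to every $W>0$, and covers the band center, where the simulated systems were smaller than the localization length.

The proof also shows why the anticorrelations of the coordination numbers cannot produce a metallic phase at $W>0$. It uses independence of the Poisson points in disjoint tiles, the symmetry of the scattering matrix, and the logarithmic capacity of the plane. The anticorrelations affect none of these.

We have not proved localization at $W=0$, because Proposition 1, the count of zeros and the Wegner estimate all require continuous randomness. We obtain no explicit bound on the localization length, and we make no claim about the three-dimensional transitions studied in Ref. [11].

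## Appendix: Construction of periodic lattices and cavities

*Proof of Lemma 1(a).* For $N\ge3$, take coarse rows $\mathbb Z\times\{2j\}$ and fine rows $N^{-1}(\mathbb Z+\frac14)\times\{2j+1\}$, with $j\in\mathbb Z$. Join each pair of consecutive points in a row to the point nearest their midpoint in each adjacent row. That point is unique.

The resulting triangles tile the plane. Each circumcircle cuts the row of the apex in a chord centered over the midpoint of the base, and it reaches no third row. Its closed disk therefore contains no fourth point, so the triangulation is Delaunay and nondegenerate.

The $i$th fine site has $m(i)$ neighbors in each adjacent coarse row, where $m=1+\mathbf 1_{\{0\}}$ on $\mathbb Z/N\mathbb Z$ after a shift of the index. Let $A_N$ be the adjacency matrix of the $N$-cycle, and put
$$\chi=(E'-A_N)^{-1}m,\qquad a_j=\cos(kj+\vartheta).$$
Set $\psi=a_j$ on row $2j$ and $\psi=(a_j+a_{j+1})\chi(i)$ on row $2j+1$. The equation $A\psi=E'\psi$ holds on the fine rows. On the coarse rows it reduces to $E'-2=4\cos^2(k/2)\langle m,\chi\rangle$, that is,
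$$4\cos^2\frac k2=\frac{(E'-2)^2}{N+2+(E'-2)g_N(E')},\qquad g_N(E')=(E'-A_N)^{-1}_{00}.\tag{13}$$

For fixed $E'\ne\pm2$, the numbers $g_N(E')$ are bounded along a subsequence. This is clear for $|E'|>2$. For $E'=2\cos q$ with $0<q<\pi$, we have $|g_N|=|\cot(Nq/2)|/(2\sin q)$, and $\sin(Nq/2)$ does not tend to zero. For a suitable large $N$, the right side of (13) thus lies in $(0,4)$.

That side is a nonconstant rational function of $E'$, and each $\chi(i)$ is a nonzero rational function. An arbitrarily small change of $E'$ therefore makes $k/\pi\in(0,1)$ rational and all $\chi(i)$ nonzero. With $\vartheta/\pi$ irrational, $\psi$ is periodic and has no zeros. ∎

*Proof of Lemma 1(b).* Take the periodic points within distance $R+10$ of the origin, and scale this disk to the unit disk. Let $T_0$ be an equilateral triangle inscribed in the unit circle, and add the vertices of $T_j=(-10)^jT_0$ for $j=1,2,3$.

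The region between $T_j$ and $T_{j+1}$ is tiled by six triangles of two types. Rescale so that $T_j$ has unit circumradius, and rotate.

- The first type has vertices $(\frac12,\pm\frac{\sqrt3}2)$ and $(10,0)$. A diameter of its circumdisk is the segment $[\frac8{19},10]$ of the first axis.
- The second type has vertices $(1,0)$ and $(5,\pm5\sqrt3)$. The corresponding diameter is $[1,\frac{95}4]$.

Neither closed disk contains another point of the configuration. These triangles are therefore Delaunay. Each vertex of $T_j$ is joined to the two vertices of $T_{j+1}$ that are not opposite to it, which gives the matrix $\Theta$. Planarity excludes bonds crossing any $T_j$. The periodic triangles at sites originally within distance $R$ keep their empty circumdisks.

A small generic displacement of the core makes the remaining triangles inside $T_1$ nondegenerate. Finally, choose a square containing the circumdisks of all triangles inside $T_3$. These triangles persist under small displacements, whatever the sites outside the square. ∎
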